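\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ball}{{\rm Ball}}
\newcommand{\lip}{{\rm lip}\,}
\newcommand{\udim}{\overline{\dim}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Lipschitz Collapse of a Metric Space of Small Hausdorff Content}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a compact subset of a Banach space has small $k$-dimensional Hausdorff content in every ball of radius $R$. We show that it can be pushed onto a set of dimension at most $k-1$ by a map which moves points by at most $R$ and whose Lipschitz constant depends only on $k$. No doubling, curvature or rectifiability assumption is made, and the result applies to every compact metric space. It gives a Lipschitz form of the filling radius and width inequalities of Gromov, Guth, Liokumovich--Lishak--Nabutovsky--Rotman and Papasoglu. It also carries the collapsing phenomenon behind Laczkovich's problem from $\R^k$ to arbitrary codimension and arbitrary norms. One consequence is that a Lipschitz map of the $k$-cube into a Banach space either has a big bi-Lipschitz piece or is close to a Lipschitz map with $(k-1)$-dimensional image.
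\end{abstract}

\section{Introduction}

The main result of this paper is a deformation theorem.

\begin{theorem}\label{t:main}
For every integer $k\geq1$ there are constants $\epsilon_k>0$ and $L_k\geq 1$ with the following property. Let $E$ be a Banach space, let $K\subset E$ be compact and nonempty, and let $R>0$. Suppose that
\begin{equation}\label{e:hyp}
h^k(K\cap\ball(x,R))\leq\epsilon_kR^k\qquad\text{for all }x\in K.
\end{equation}
Then there is an $L_k$-Lipschitz map $P:E\to E$ such that
\[
\|P(y)-y\|\leq R\quad\text{for all }y\in E,\qquad\text{and}\qquad\udim P(K)\leq k-1 .
\]
\end{theorem}

Here $h^k$ is Hausdorff content and $\udim$ is upper Minkowski dimension, which dominates Hausdorff dimension. Condition \eqref{e:hyp} holds whenever $R^k\geq h^k(K)/\epsilon_k$, so a displacement of order $h^k(K)^{1/k}$ always suffices. A cube in $\R^k$ shows that this order is optimal, and a cube in $\R^{k-1}$ shows that the dimension $k-1$ is optimal. The Kuratowski embedding gives an intrinsic statement.

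\begin{cor}\label{c:metric}
Let $\M$ be a compact metric space in which $h^k(B)\leq\epsilon_kR^k$ for every ball $B$ of radius $R$. Then there are a metric space $\M'$ with $\udim\M'\leq k-1$ and an $L_k$-Lipschitz surjection $p:\M\to\M'$ such that
\[
|\dist(p(x),p(y))-\dist(x,y)|\leq2R\qquad\text{for all }x,y\in\M .
\]
\end{cor}

In particular this holds for every closed Riemannian $k$-manifold, with $R=C(k)\,{\rm Vol}(\M)^{1/k}$.

Two lines of earlier work lead to Theorem \ref{t:main}. The first is topological. Szpilrajn \cite{Sz} showed that a space with $\cH^k$ measure zero has topological dimension at most $k-1$. Gromov \cite{Gr} bounded the filling radius of a manifold in terms of its volume, and Guth \cite{Gu1,Gu2} bounded the filling radius and the Urysohn width under a local volume hypothesis. Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR} proved the width bound for metric spaces under a hypothesis of the form \eqref{e:hyp}; see Papasoglu \cite{Pa} for a short proof and Nabutovsky \cite{Na} for good constants. These theorems produce a continuous map with small fibers into a $(k-1)$-dimensional complex. To our knowledge none of the constructions bounds its Lipschitz constant. Corollary \ref{c:metric} and Szpilrajn's theorem give back the width bound for compact spaces, though with much worse constants than those of \cite{Na}.

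The second line concerns $E=\R^k$, where the Lipschitz bound is already a serious matter. Laczkovich asked in 1991 whether every set of positive measure in $\R^k$ has a Lipschitz map onto a cube. The planar case goes back to Preiss (see \cite{ACP,Ma}). The general case was settled only recently by G\'asp\'ar \cite{Ga}, using proximal maps of convex functions. The case $E=\R^k$ of Theorem \ref{t:main} implies this positive answer, and we do not claim that case as new. (Let $A\subset[0,1]^k$ be compact with measure close to $1$. Collapse the sets $\{x\in[0,1]^k:\dist(x,A)\geq1/i\}$ with $R=1/4$. By a degree argument, a limit of the resulting maps sends $A$ over $[\frac14,\frac34]^k$.) In metric spaces there are qualitative perturbation theorems of Bate \cite{Ba} and Tak\'a\v{c} \cite{Ta}. They lower the measure or dimension of an image under assumptions of unrectifiability, or on the curves carried by a measure.

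We record three further consequences. The bi-Lipschitz decomposition theorem of Jones \cite{Jo} and Schul \cite{Sc} leaves an exceptional set whose image has small Hausdorff content. Theorem \ref{t:main} turns small content into an actual loss of dimension.

\begin{cor}\label{c:sard}
Let $0<\alpha<1$ and let $f$ be a $1$-Lipschitz map of $[0,1]^k$ into a Banach space $E$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There is a set $F\subset[0,1]^k$ of measure at least $c(\alpha,k)>0$ on which $\|f(x)-f(y)\|\geq\alpha|x-y|$.
\item[(b)] There is an $L_k$-Lipschitz map $g:[0,1]^k\to E$ with $\|g-f\|_\infty\leq C(k)\alpha^{1/k}$ and $\udim g([0,1]^k)\leq k-1$.
\end{enumerate}
\end{cor}

A Lipschitz deformation controls the mass of every current at once. This gives a filling inequality which is linear in the mass and needs neither integer multiplicities nor rectifiability.

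\begin{cor}\label{c:fill}
Let $T$ be a normal $k$-current, in the sense of \cite{AK}, in a Banach space. Suppose that $\partial T=0$ and that the support $K$ of $T$ is compact and satisfies \eqref{e:hyp}. Then $T=\partial S$ for a normal current $S$ supported within distance $R$ of $K$, with $\mass(S)\leq C(k)R\,\mass(T)$. In particular, every normal $k$-cycle $T$ with compact support $K$ has a filling of mass at most $C(k)\,h^k(K)^{1/k}\,\mass(T)$.
\end{cor}

For Euclidean targets the Lipschitz constant can be taken close to $1$, which has the following effect.

\begin{cor}\label{c:typical}
Let $\M$ be a nonempty compact metric space. For a residual set of $1$-Lipschitz maps $f:\M\to\R^n$, in the uniform metric, the Hausdorff dimension of $f(\M)$ is an integer $d$, and $\cH^d(f(\M))>0$.
\end{cor}

The proof of Theorem \ref{t:main} has two parts. The first is a Euclidean statement, Lemma \ref{l:euclid}, with Lipschitz constant $1+\eta$ and with bounds independent of the ambient dimension. It starts from a convex function on $\R^k$ supplied by optimal transport, and averages it over linear maps $\R^n\to\R^k$; compare the transport proof of the Michael--Simon inequality in \cite{Ca}. The result is a map that shrinks all $k$-dimensional volumes near $K$. By Kaufman's example \cite{Ka}, such a derivative bound says little about the size of the image. We therefore also make the map almost affine on each ball of a cover.

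The second part passes to a Banach space. Each change to Euclidean coordinates costs a constant factor, so we can afford only one. We select balls in the spirit of the good balls of \cite{Gr,Gu1}. Their overlap is unbounded; Guth dealt with this by showing that points of high multiplicity occupy exponentially little volume. We build such a decay into the selection, so that a ball lying near many larger balls carries exponentially little content. Distances to the centers then provide Euclidean coordinates. We collapse in these coordinates one ball at a time, from the smallest to the largest. We return to $E$ by a partition of unity related to the gentle partitions of Lee and Naor \cite{LN}. We do not know whether $P(K)$ can always be placed in a $(k-1)$-dimensional polyhedron with the same bounds.

We now fix terminology and deduce the corollaries. Balls are closed. The Hausdorff content of a set $A$ is
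\[
h^k(A)=\inf\Big\{\sum\diam(U_i)^k:\ A\subset\bigcup U_i\Big\}.
\]
If $N(A,\delta)$ is the least number of balls of radius $\delta$ needed to cover $A$, then $\udim A=\limsup_{\delta\to0}\log N(A,\delta)/\log(1/\delta)$.

\begin{proof}[Proof of Corollary \ref{c:metric}]
Embed $\M$ isometrically in $\ell^\infty(\M)$, and put $\M'=P(\M)$ and $p=P|_\M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sard}]
By \cite[Theorem 1.1]{Sc} there are $M=M(\alpha,k)$ sets $F_i$ on which the inequality in (a) holds, with $h^k(f([0,1]^k\setminus\bigcup F_i))\leq C(k)\alpha$. We may take the $F_i$ closed. If each has measure less than $\alpha/M$, then $h^k(f([0,1]^k))\leq C'(k)\alpha$. Apply Theorem \ref{t:main} to $K=f([0,1]^k)$ and put $g=P\circ f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:fill}]
The normal current $P_\#T$ is supported in an $\cH^k$-null set, so it vanishes \cite[Theorem 3.9]{AK}. Let $H(t,y)=(1-t)y+tP(y)$. This map is $R$-Lipschitz in $t$ and $L_k$-Lipschitz in $y$. By the product construction of \cite[Section 2.3]{We}, the current $S=-H_\#([0,1]\times T)$ is normal, has boundary $T-P_\#T=T$, and has mass at most $(k+1)RL_k^k\,\mass(T)$. For the last assertion take $R^k=h^k(K)/\epsilon_k$; if $h^k(K)=0$ then $T=0$.
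\end{proof}

\begin{proof}[Proof of Corollary \ref{c:typical}]
Let $N_s$ be the set of $1$-Lipschitz $f$ with $\cH^s(f(\M))=0$. By compactness the condition $h^s(f(\M))<a$ is open, so $N_s$ is a $G_\delta$ set. Hence so is the set $Z_k=\bigcap_iN_{k-1+1/i}$ of maps whose image has Hausdorff dimension at most $k-1$.

If $f\in N_k$, apply Lemma \ref{l:euclid} below to $f(\M)$ with $D=\eta^4$. The maps $(1+\eta)^{-1}T\circ f$ lie in $Z_k$ and tend to $f$ as $\eta\to0$. Thus $N_k\setminus Z_k\subset\overline{Z_k}\setminus Z_k$, which is meager. For $f$ outside all these meager sets, take $d=k-1$, where $k$ is the least positive integer with $f\in N_k$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

\subsection{Definitions}

We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on $k$. The norm of $E$ is $\|\cdot\|$, Euclidean norms are $|\cdot|$, and $t_+=\max(t,0)$. If $B$ is a ball, then $tB$ is the concentric ball with $t$ times the radius. For a map $F$ from $E$ to a normed space put
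\[
\lip F(y)=\limsup_{y'\to y}\frac{\|F(y')-F(y)\|}{\|y'-y\|}.
\]
If $\lip F\leq L$ everywhere, then $F$ is $L$-Lipschitz, as one sees by restricting to segments.

Lipschitz maps do not increase $\udim$, and $\udim$ of a finite union is the maximum over the pieces. A compact set with $h^k<a$ can be covered by finitely many balls centered on it whose radii are positive and satisfy $\sum\rho_i^k<a$.

\subsection{The proof}

The Euclidean input is the following lemma. It is proved in Section \ref{s:euclid}.

\begin{lemma}\label{l:euclid}
There is a constant $C_1=C_1(k)$ with the following property. Let $n\geq1$ and $0<\eta\leq1$. Let $A\subset\R^n$ be covered by finitely many balls whose radii satisfy $\sum\rho_i^k\leq D^k$. Then there is a $(1+\eta)$-Lipschitz map $T:\R^n\to\R^n$ such that
\[
|T(x)-x|\leq C_1\eta^{-3}D\quad\text{for all }x,\qquad\udim T(A)\leq k-1 .
\]
\end{lemma}

By scaling we may assume that $R=20$. Let $0<\epsilon\leq1/100$ be a small number, to be fixed in terms of $k$. Implied constants will never depend on $\epsilon$. We first choose the balls.

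\begin{lemma}\label{l:balls}
If $\epsilon_k$ is small enough in terms of $k$ and $\epsilon$, then there are balls $B_j=\ball(x_j,r_j)$, numbers $\eta_j\in(0,1]$ and sets $K_j\subset3B_j$, for $1\leq j\leq N$, with the following properties. The radii are powers of $2$, they satisfy $\epsilon\geq r_1\geq\dots\geq r_N$, and $K=\bigcup K_j$. Moreover:
\begin{enumerate}
\item[(a)] For $y\in E$ and $0<r\leq s\leq2$,
\[
\#\{j:\ r_j=r,\ \|y-x_j\|\leq s\}\lesssim(s/r)^k .
\]
\item[(b)] For $y\in E$ we have $\sum_{j:\,y\in6B_j}\eta_j\lesssim1$. If $j\leq l$ and $6B_j$ meets $6B_l$, then $\eta_l\leq4\eta_j$.
\item[(c)] $K_j$ is covered by finitely many balls whose radii satisfy $\sum\rho^k\leq(\epsilon\eta_j^5r_j)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=2^{-2k-3}\epsilon^k$ and $\epsilon'=20^k\epsilon_k$, and require that $3\epsilon'<\gamma\epsilon^k$. Consider finite covers of $K$ by balls centered on $K$ with radii in $(0,1]$. Choose one, $\{\ball(p,\rho_p)\}$, with distinct centers, for which $\sum\rho_p^k$ is within $\epsilon'$ of the infimum. Let $\mu=\sum\rho_p^k\delta_p$.

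For $y\in E$, the set $K\cap\ball(y,9)$ is empty or lies in a ball of radius $18$ centered on $K$. By \eqref{e:hyp} it has a cover of the same kind with sum less than $2\epsilon'$. This cover can replace all our balls with centers in $\ball(y,8)$. Hence
\begin{equation}\label{e:start}
\mu(\ball(y,8))\leq3\epsilon'<\gamma\epsilon^k .
\end{equation}

Define $\lambda>0$ by $e^\lambda=1+2^{-4k-2}$. For $r=8,4,2,\dots$ we construct measures $\nu_r$, starting from $\nu_8=\mu$. Call an atom $x$ of $\nu_r$ \emph{heavy} if $\nu_r(\ball(x,r))\geq\gamma r^k$. Let $X_r$ be a maximal set of heavy atoms with mutual distances greater than $2r$. Put
\[
\tau_r(y)=\min\big\{1,\ (7-\dist(y,X_r)/r)_+\big\},
\]
with $\tau_r=0$ if $X_r$ is empty. Let $\nu_{r/2}$ be the restriction of $e^{\lambda\tau_r}\nu_r$ to the complement of $\bigcup_{x\in X_r}\ball(x,2r)$. Thus all heavy atoms are removed, and the surviving atoms near $X_r$ gain weight.

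By \eqref{e:start}, $X_r$ is empty for $r>\epsilon$. An atom never loses weight while it survives, so it would become heavy for small $r$. Hence every atom is eventually removed. List the balls $\ball(x,r)$, $x\in X_r$, as $B_1,\dots,B_N$ in order of non-increasing radius.

If $\ball(y,r/2)$ contains an atom $x$ of $\nu_{r/2}$, then it lies in $\ball(x,r)$, and $x$ was not heavy for $\nu_r$. So its $\nu_{r/2}$ measure is at most $2\gamma r^k$. Together with \eqref{e:start}, this gives $\nu_s(\ball(y,s))\leq2^{k+1}\gamma s^k$ for all $y$ and all dyadic $s\leq8$. Since $\nu_{r/2}\leq e^\lambda\nu_r$ and $e^{5\lambda}\leq2$, we get
\begin{equation}\label{e:near}
\nu_r(\ball(y,s))\leq2^{k+2}\gamma s^k\qquad\text{for dyadic }r\leq s\leq\min(32r,8).
\end{equation}
In particular, for $x\in X_r$,
\[
(e^\lambda-1)\,\nu_r(\ball(x,7r))\leq\gamma r^k\leq\nu_r(\ball(x,r)).
\]
So the mass gained near $x$ is at most the mass removed from $\ball(x,r)$. The balls $\ball(x,r)$, $x\in X_r$, are disjoint. If $\ball(x,7r)$ meets $\ball(y,s)$, then $\ball(x,r)\subset\ball(y,s+8r)$. Therefore
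\begin{equation}\label{e:transport}
\nu_{r/2}(\ball(y,s))\leq\nu_r(\ball(y,s+8r))\qquad\text{for all }y\in E,\ s>0 .
\end{equation}
We claim that
\[
\nu_r(\ball(y,s/2))\leq2^{k+2}\gamma s^k\qquad\text{for all dyadic }r\leq s\leq8 .
\]
For $r\geq s/32$ this follows from \eqref{e:near}. For smaller $r$, repeated use of \eqref{e:transport} bounds the left side by $\nu_{s/32}(\ball(y,s))$, and \eqref{e:near} applies again. The balls $B_j$ of radius $r$ are disjoint and have $\nu_r$ measure at least $\gamma r^k$, so the claim implies (a).

Next put $W_r=\sum_{s>r}\tau_s$, where $s$ runs over dyadic numbers. This function is $(1/r)$-Lipschitz, and it increases as $r$ decreases. Define
\[
\eta_j=\exp\big(-\lambda W_{r_j}(x_j)/5k\big).
\]
If $y\in6B_j$, then $\eta_j$ is within a factor $2$ of $\exp(-\lambda W_{r_j}(y)/5k)$. This gives the second part of (b). List the distinct radii of the balls with $y\in6B_j$ in decreasing order. For each such radius $r$ we have $\tau_r(y)=1$, so $W_r(y)\geq a-1$ when $r$ is the $a$-th radius on the list. By (a), each radius belongs to boundedly many of these balls. Summing a geometric series gives the first part of (b).

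Finally, assign each atom $p$ to an index $j$ such that $p$ is removed at the stage $r_j$ and $p\in2B_j$. Let $K_j$ be the part of $K$ covered by the balls $\ball(p,\rho_p)$ with $p$ assigned to $j$. For such $p$,
\[
\nu_{r_j}(\{p\})=e^{\lambda W_{r_j}(p)}\rho_p^k\geq e^{-2\lambda}\eta_j^{-5k}\rho_p^k .
\]
By \eqref{e:near}, the sum of these $\rho_p^k$ is at most $2^{2k+3}\gamma\eta_j^{5k}r_j^k=(\epsilon\eta_j^5r_j)^k$. This is (c). It also shows that $\rho_p\leq r_j$, so $K_j\subset3B_j$.
\end{proof}

We now introduce Euclidean coordinates. Let $q=2k+2$ and $\beta=q/k$. For $y\in E$ put
\[
d_j=r_j+\|y-x_j\|,\qquad\sigma_j=r_j/d_j,\qquad s_j=(\sigma_j^k-r_j^k)_+=\sigma_j^k(1-d_j^k)_+ .
\]
Summing Lemma \ref{l:balls}(a) over dyadic annuli shows that $\sum\sigma_l^{k+1}\lesssim1$, where the sum is over the $l$ with $d_l\leq2$ and with a given radius. Summing over the radii, we obtain for all $j$ and $y$
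\begin{equation}\label{e:sum}
\sum_{l\geq j,\ d_l\leq2}r_l\,\sigma_l^{k+1}\lesssim r_j .
\end{equation}
When $d_l\leq2$ we have $r_l\leq2\sigma_l$. So there is a constant $C_0=C_0(k)$ such that for all $y$
\begin{equation}\label{e:far}
\sum_{d_l\leq2}(4r_l)^q\leq C_0 .
\end{equation}
Let $\Lambda=13^q(2+C_0)$ and $\omega(t)=\min\{1,(\Lambda+1-t)_+\}$. Define
\[
A_j=\sum_{i\leq j}s_i^\beta,\qquad u_j=r_j\,s_j\,\omega(A_j),\qquad v_j=\eta_j\,(6r_j-\|y-x_j\|)_+ ,
\]
and let
\[
\Phi=(u_1,\dots,u_N,v_1,\dots,v_N):E\to\R^{2N}.
\]
The coordinates $u_j$ will be used to recover $y$ approximately. The coordinate $v_j$ will confine the $j$-th collapse to $6B_j$.

\begin{lemma}\label{l:Phi}
$\Phi$ is $L_0$-Lipschitz, where $L_0$ depends only on $k$.
\end{lemma}

\begin{proof}
Fix $y$. By Lemma \ref{l:balls}(b), $\sum(\lip v_j)^2\lesssim1$. Let $J$ be the set of $j$ with $d_j(y)\leq1$ and $A_j(y)\leq\Lambda+1$. If $j\notin J$, then $u_j$ vanishes near $y$. Since $\sigma_j^k\leq s_j+r_j^k$, estimate \eqref{e:far} gives
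\begin{equation}\label{e:J}
\sum_{j\in J}\sigma_j^q\lesssim\sum_{j\in J}s_j^\beta+\sum_{j\in J}r_j^q\lesssim1 .
\end{equation}
We have $\lip s_i\leq k\sigma_i^k/d_i$, and hence $\lip(s_i^\beta)\leq q\sigma_i^q/r_i$. Both quantities vanish if $d_i(y)>1$. So for $j\in J$,
\[
\lip u_j\leq k\sigma_j^{k+1}+q\,r_j\sigma_j^k\sum_{i\in J,\ i\leq j}\frac{\sigma_i^q}{r_i}.
\]
The first term is bounded in $\ell^2(J)$ by \eqref{e:J}, because $2(k+1)=q$. By Minkowski's inequality, \eqref{e:sum} and \eqref{e:J}, the $\ell^2(J)$ norm of the second term is at most
\[
q\sum_{i\in J}\frac{\sigma_i^q}{r_i}\Big(\sum_{j\in J,\ j\geq i}r_j^2\sigma_j^{2k}\Big)^{1/2}\lesssim\sum_{i\in J}\sigma_i^q\lesssim1 .\qedhere
\]
\end{proof}

The next step is to collapse $\Phi(K)$.

\begin{lemma}\label{l:collapse}
If $\epsilon$ is small enough, there is an $L$-Lipschitz map $\Phi^*:E\to\R^{2N}$, with $L$ depending only on $k$, such that $\udim\Phi^*(K)\leq k-1$ and the following holds. If $y$ lies in none of the balls $6B_j$, then $\Phi^*(y)=\Phi(y)$. Otherwise $\Phi^*(y)$ lies in the closed convex hull of $\Phi(\ball(y,12r_j))$, where $j$ is the least index with $y\in6B_j$.
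\end{lemma}

\begin{proof}
Put $I_j(y)=\{l\geq j:y\in6B_l\}$. By Lemma \ref{l:balls}(b) there is $L=L(k)$ such that $L_0\prod_{l\in I_1(y)}(1+2\eta_l)\leq L$ for all $y$. Let
\[
e_j(y)=C_1L\epsilon\sum_{l\in I_j(y)}\eta_l^2r_l .
\]
For $l\in I_j(y)$ we have $\sigma_l(y)\geq1/7$ and $d_l(y)\leq 2$. So \eqref{e:sum} and Lemma \ref{l:balls}(b) allow us to choose $\epsilon$, in terms of $k$ only, so that
\begin{equation}\label{e:small}
e_j(y)\leq\e�ta_j^2r_j/4\qquad\text{whenever }y\in6B_j .
\end{equation}

Starting from $\Phi_{N+1}=\Phi$, we construct maps $\Phi_N,\dots,\Phi_1$ such that for all $y$:
\begin{enumerate}
\item[(i)] $\lip\Phi_j(y)\leq L_0\prod_{l\in I_j(y)}(1+2\eta_l)$;
\item[(ii)] $|\Phi_j(y)-\Phi(y)|\leq e_j(y)$;
\item[(iii)] $\Phi_j(y)$ lies in the closed convex hull of $\Phi\big(\{y\}\cup\bigcup_{l\in I_j(y)}6B_l\big)$;
\item[(iv)] $\udim\Phi_j(K_l)\leq k-1$ for all $l\geq j$.
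\end{enumerate}

Suppose that $\Phi_{j+1}$ has been constructed. It is $L$-Lipschitz by (i). Apply Lemma \ref{l:euclid} to $\Phi_{j+1}(K_j)$, with $\eta=\eta_j$ and, by Lemma \ref{l:balls}(c), with $D=L\epsilon\eta_j^5r_j$. We obtain a $(1+\eta_j)$-Lipschitz map $T_j$ which moves points by at most $C_1L\epsilon\eta_j^2r_j$ and satisfies $\udim T_j(\Phi_{j+1}(K_j))\leq k-1$.

Let $\pi_j$ be the nearest point projection onto the closed convex hull of $\Phi(6B_j)$. For $z\in\R^{2N}$ put
\[
c_j(z)=\min\Big\{1,\Big(\frac{z_{N+j}}{\eta_jr_j}-1\Big)_+\Big\},\qquad\Theta_j(z)=(1-c_j(z))\,z+c_j(z)\,\pi_jT_j(z).
\]
Set $\Phi_j=\Theta_j\circ\Phi_{j+1}$ on $6B_j$, and $\Phi_j=\Phi_{j+1}$ elsewhere. Then (iii) holds.

Let $y\in6B_j$ and $z=\Phi_{j+1}(y)$. Since $\pi_j$ is $1$-Lipschitz and fixes $\Phi(y)$, both $z$ and $\pi_jT_j(z)$ are within $e_j(y)$ of $\Phi(y)$. This proves (ii). By \eqref{e:small} it also gives
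\[
|z_{N+j}-v_j(y)|\leq\eta_jr_j/4,\qquad|\pi_jT_j(z)-z|\leq\eta_j^2r_j/2 .
\]
The first inequality shows that $c_j(z)=1$ if $y\in3B_j$, and that $c_j(z)=0$ if $\|y-x_j\|\geq\frac{11}2r_j$. In particular, the two formulas for $\Phi_j$ agree near the boundary of $6B_j$. For any $z'$,
\begin{align*}
\Theta_j(z')-\Theta_j(z)={}&(1-c_j(z'))(z'-z)+c_j(z')\big(\pi_jT_j(z')-\pi_jT_j(z)\big)\\
&+\big(c_j(z')-c_j(z)\big)\big(\pi_jT_j(z)-z\big).
\end{align*}
The function $c_j$ is $(\eta_jr_j)^{-1}$-Lipschitz, so the norm of this vector is at most $(1+2\eta_j)|z'-z|$. This proves (i).

Since $K_j\subset3B_j$, we have $\Phi_j(K_j)=\pi_jT_j(\Phi_{j+1}(K_j))$. For $l>j$, the set $\Phi_j(K_l)$ is contained in the union of $\Phi_{j+1}(K_l)$ and its image under $\Theta_j$, which is Lipschitz on bounded sets. This proves (iv). The map $\Phi^*=\Phi_1$ has the required properties.
\end{proof}

It remains to return to $E$. Let $M=7^q(2\cdot13^k)^\beta$. For $z\in\R^{2N}$ put
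\[
\chi_j(z)=M\,(z_j/r_j)_+^\beta,\qquad S_j(z)=\sum_{i\leq j}\chi_i(z),\qquad S_0=0 .
\]
With $g(t)=(1-t)_+^2$, define
\begin{equation}\label{e:Psi}
\Psi(z,y)=y+\sum_{l=1}^N\big(g(S_{l-1}(z))-g(S_l(z))\big)(x_l-y).
\end{equation}
This is a $C^1$ map $\R^{2N}\times E\to E$. It is affine in $y$, with derivative $g(S_N(z))\,{\rm Id}$. Our map is
\[
P(y)=\Psi(\Phi^*(y),y).
\]
The collapse may have changed the coordinates of the small balls drastically. The next lemma says that $\Psi$ ignores those coordinates.

\begin{lemma}\label{l:active}
Let $y\in E$ and $z=\Phi^*(y)$. If $S_{l-1}(z)<1$, then
\begin{equation}\label{e:active}
0\leq z_l\leq13^kr_l\,\sigma_l(y)^k,\qquad\text{and}\qquad z_l=0\ \text{ if }\ d_l(y)>2 .
\end{equation}
If $y\in K$, then $S_N(z)\geq1$.
\end{lemma}

\begin{proof}
If $y$ lies in no ball $6B_j$, then $y\notin K$ and $z=\Phi(y)$, so there is nothing to prove. Otherwise let $j$ be least with $y\in6B_j$, and let $B=\ball(y,12r_j)$. Recall that $z$ lies in the closed convex hull of $\Phi(B)$.

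For $y'\in B$ and $i\leq j$ we have $|d_i(y')-d_i(y)|\leq12r_j\leq12r_i$. Hence
\[
1/13\leq\sigma_i(y')/\sigma_i(y)\leq13 .
\]
Also $12r_j\leq1/4$, so $s_i(y')=0$ if $d_i(y)>2$. Therefore \eqref{e:active} holds for all $l\leq j$, and it suffices to show that $S_j(z)\geq1$.

Let $I=\{i\leq j:d_i(y)\leq1/4\}$. We have $j\in I$ and $\sigma_j(y)\geq1/7$. So there is a least $m\leq j$ for which the sum
\[
\Sigma=\sum_{i\in I,\ i\leq m}\sigma_i(y)^q
\]
is at least $7^{-q}$. By minimality, $\Sigma\leq2$. If $1/4<d_i(y)\leq2$, then $\sigma_i(y)\leq4r_i$. So \eqref{e:far} gives
\[
A_m(y')\leq13^q(\Sigma+C_0)\leq\Lambda\qquad\text{for all }y'\in B .
\]
Thus $u_i=r_is_i$ on $B$ for all $i\leq m$. If moreover $i\in I$, then $d_i\leq1/2$ on $B$. It follows that $u_i\geq r_i\sigma_i(y)^k/(2\cdot13^k)$ on $B$, and the same lower bound holds for $z_i$. Hence $S_j(z)\geq S_m(z)\geq7^q\,\Sigma\geq1$.
\end{proof}

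We can now check the three assertions about $P$. Fix $y$ and $z=\Phi^*(y)$, and write $d_l,\sigma_l$ for the values at $y$ and $\chi_l,S_l$ for the values at $z$. If $S_{l-1}<1$, then \eqref{e:active} gives $\chi_l\|x_l-y\|\lesssim\sigma_l^qd_l\leq r_l\sigma_l^{k+1}$, and $\chi_l=0$ unless $d_l\leq2$. So by \eqref{e:sum}, for every $j$,
\begin{equation}\label{e:tail}
\sum_{l\geq j,\ S_{l-1}<1}\chi_l\,\|x_l-y\|\lesssim r_j .
\end{equation}
Both $g$ and $g'$ are $2$-Lipschitz on $[0,\infty)$ and vanish on $[1,\infty)$. Hence \eqref{e:Psi} and \eqref{e:tail} give $\|P(y)-y\|\lesssim r_1\leq\epsilon$. This is at most $R$ if $\epsilon$ is small.

For the Lipschitz bound, differentiate \eqref{e:Psi} with respect to $\chi_j$:
\[
\frac{\partial\Psi}{\partial\chi_j}=-g'(S_j)(x_j-y)+\sum_{l>j}\big(g'(S_{l-1})-g'(S_l)\big)(x_l-y).
\]
This vanishes if $S_j\geq1$. By \eqref{e:tail}, its norm is $\lesssim d_j+r_j\lesssim r_j/\sigma_j$. If $z_j=0$ then $\partial\chi_j/\partial z_j=0$. If $S_j<1$ and $z_j>0$, then $1/\sigma_j\leq13(z_j/r_j)^{-1/k}$ by \eqref{e:active}. Since $\beta-1-1/k=\beta/2$, we get
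\[
\Big\|\frac{\partial\Psi}{\partial z_j}\Big\|\lesssim\frac{(z_j/r_j)^{\beta-1}}{\sigma_j}\lesssim\chi_j^{1/2},
\qquad\text{and so}\qquad
\sum_j\Big\|\frac{\partial\Psi}{\partial z_j}\Big\|^2\lesssim\sum_{j:\,S_j<1}\chi_j\leq1 .
\]
By the Cauchy--Schwarz inequality, the derivative of $\Psi$ in $z$ at $(z,y)$ has norm $\lesssim1$ as a map from Euclidean $\R^{2N}$ to $E$. Therefore $\lip P(y)\lesssim L+1$ for every $y$, and $P$ is Lipschitz with a constant depending only on $k$.

Finally, if $y\in K$ then $g(S_N(z))=0$ by Lemma \ref{l:active}, so $P(y)=\Psi(z,0)$. Thus $P(K)$ is the image of $\Phi^*(K)$ under the map $\Psi(\cdot,0)$, which is Lipschitz on bounded sets. Hence $\udim P(K)\leq k-1$. Theorem \ref{t:main} follows, given Lemma \ref{l:euclid}.

\section{Euclidean estimates}\label{s:euclid}

This section contains the proof of Lemma \ref{l:euclid}. We may assume that $n\geq k$, since otherwise the identity map will do. We begin in $\R^k$ and then pass to $\R^n$ by averaging.

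\begin{lemma}\label{l:convex}
Let $U\subset\R^k$ be a finite union of balls with radii $\rho_i>0$. There is a convex function $\varphi:\R^k\to\R$ with $1$-Lipschitz gradient such that $|\nabla\varphi|\leq2(\sum\rho_i^k)^{1/k}$ everywhere and $\Delta\varphi\geq1$ almost everywhere in $U$.
\end{lemma}

This is the full-dimensional ingredient. It belongs to the same circle of ideas as \cite{Ga}, and we claim no novelty for it. A short proof is given in the appendix.

In the next two lemmas, $\ball(p_i,\rho_i)$ is a finite family of balls in $\R^n$ with $\rho_i>0$ and $\sum\rho_i^k\leq D^k$.

\begin{lemma}\label{l:step}
Let $0<\tau<1$. There are a $(1+\tau)$-Lipschitz map $T:\R^n\to\R^n$ and symmetric matrices $0\leq Q_i\leq I$ such that $|T(x)-x|\lesssim\tau^{-2}D$ for all $x$, and
\[
|T(x)-T(p_i)-Q_i(x-p_i)|\lesssim\tau\rho_i\qquad\text{for }x\in\ball(p_i,\rho_i).
\]
The $k$-th largest eigenvalue of each $Q_i$ is at most $1-c$, where $c=c(k)\in(0,1)$.
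\end{lemma}

\begin{proof}
Let $G$ be a $k\times n$ matrix of independent random signs. For a unit vector $e$ we have $\bE|Ge|^2=k$ and $\bE|Ge|^4\leq3k^2$. There is $c_0=c_0(k)>0$ such that, for every $k$-dimensional subspace $V\subset\R^n$,
\begin{equation}\label{e:sv}
\mathbb{P}\big(|Gv|\geq c_0|v|\text{ for all }v\in V\big)\geq2c_0 .
\end{equation}
Indeed, by the Paley--Zygmund inequality, the inner product of a row of $G$ with a given unit vector has modulus at least $1/2$ with probability at least $3/16$. Apply this to each row in turn, with a unit vector of $V$ orthogonal to the earlier rows. We find that $|\det(G|_V)|\geq2^{-k}$ with probability at least $(3/16)^k$. The squared Hilbert--Schmidt norm of $G|_V$ has mean $k^2$, so \eqref{e:sv} follows from Markov's inequality.

Fix $t=t(k)\geq1$ with $k/t^2\leq c_0$. For each $G$, let $\varphi_G$ be given by Lemma \ref{l:convex} for the set
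\[
U_G=\bigcup_i\ball(Gp_i,4t\tau^{-2}\rho_i)\subset\R^k .
\]
Then $|\nabla\varphi_G|\leq8t\tau^{-2}D$ and $0\leq D^2\varphi_G\leq I$. Let $\kappa$ be a smooth probability density supported in the unit ball of $\R^k$. For $x\in\R^n$ and $s\geq0$ put
\[
Y(x,s)=\frac1k\,\bE\int G^T\nabla\varphi_G(Gx+sw)\,\kappa(w)\,dw .
\]
Pairing with a unit vector $e$ and using $\bE|Ge|\leq k$, we see that $|Y|\leq8t\tau^{-2}D$ and that $Y$ is $1$-Lipschitz in $s$. For $s>0$, the derivative of $Y$ in $x$ is
\[
H(x,s)=\frac1k\,\bE\big[G^TM_G(x,s)G\big],\qquad M_G(x,s)=\int D^2\varphi_G(Gx+sw)\,\kappa(w)\,dw .
\]
Since $\bE[G^TG]=kI$, we have $0\leq H\leq I$. So $x\mapsto x-Y(x,s)$ is $1$-Lipschitz for $s>0$, and by continuity also for $s=0$. The smoothness of $\kappa$ gives $\|M_G(x,s)-M_G(x',s)\|\lesssim|G(x-x')|/s$. Hence
\begin{equation}\label{e:third}
\|H(x,s)-H(x',s)\|\lesssim\frac1s\sup_{|e|=1}\bE\big[|Ge|^2|G(x-x')|\big]\lesssim\frac{|x-x'|}s .
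\end{equation}

We let the smoothing scale depend on the point. Define
\[
\delta(x)=\max_i\big(2\rho_i/\tau-\tau|x-p_i|\big)_+,\qquad T(x)=x-Y(x,\delta(x)),
\]
and $Q_i=I-H(p_i,\delta(p_i))$. The function $\delta$ is $\tau$-Lipschitz, so $T$ is $(1+\tau)$-Lipschitz. For $x\in\ball(p_i,\rho_i)$, replacing $\delta(x)$ by $\delta(p_i)$ changes $Y$ by at most $\tau\rho_i$. Since $\delta(p_i)\geq2\rho_i/\tau$, the affine approximation now follows from \eqref{e:third}.

It remains to bound the eigenvalues. Fix $i$, and let $l$ attain the maximum in $\delta(p_i)$. Then $|p_i-p_l|\leq2\tau^{-2}\rho_l$ and $\delta(p_i)\leq2\rho_l/\tau$. With probability at least $1-c_0$ we have $|G(p_i-p_l)|\leq t|p_i-p_l|$. In that case $\ball(Gp_i,\delta(p_i))\subset U_G$, so the nonnegative matrix $M_G=M_G(p_i,\delta(p_i))$ has trace at least $1$.

Let $e_1,\dots,e_k$ be orthonormal eigenvectors for the $k$ smallest eigenvalues of $H(p_i,\delta(p_i))$, and let $V$ be their span. With probability at least $c_0$, the event in \eqref{e:sv} and the trace bound both hold. Then
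\[
\sum_{a=1}^k\langle M_GGe_a,Ge_a\rangle\geq c_0^2\,{\rm tr}\,M_G\geq c_0^2 .
\]
So the sum of these $k$ eigenvalues is at least $c_0^3/k$, and the largest of them is at least $c=c_0^3/k^2$.
\end{proof}

Repeating this step makes every ball thin.

\begin{lemma}\label{l:thin}
There is $C_2=C_2(k)\geq1$ such that the following holds for $0<\theta\leq1/2$. There is a $(1+\theta)$-Lipschitz map $T:\R^n\to\R^n$ with $|T(x)-x|\lesssim\theta^{-3}D$ for all $x$, such that each set $T(\ball(p_i,\rho_i))$ is covered by at most $C_2\theta^{1-k}$ balls of radius $\theta\rho_i$.
\end{lemma}

\begin{proof}
Choose an integer $m\lesssim\log(1/\theta)$ with $(1-c)^{m/k}\leq\theta/4$. Let $\tau=c'\theta/m$, where $c'=c'(k)$ is small. Then $(1+\tau)^m\leq1+\theta\leq2$. Apply Lemma \ref{l:step} to the balls $\ball(p_i,2\rho_i)$ to get $T_1$. Apply it to the balls $\ball(T_1(p_i),2\rho_i)$ to get $T_2$, and continue in this way. Let $T=T_m\circ\dots\circ T_1$. This map is $(1+\theta)$-Lipschitz, and its displacement is $\lesssim m\tau^{-2}D\lesssim\theta^{-3}D$.

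At each step, the image of $\ball(p_i,\rho_i)$ lies in the ball of radius $2\rho_i$ about the image of $p_i$. Let $Q$ be the product of the $m$ matrices associated with the index $i$. Each of them has norm at most $1$, so the errors simply add. If $c'$ is small enough, we obtain
\[
|T(x)-T(p_i)-Q(x-p_i)|\leq\theta\rho_i/4\qquad\text{on }\ball(p_i,\rho_i).
\]
The product of the $k$ largest singular values of a matrix is the norm of its $k$-th exterior power, and so is submultiplicative. For $Q$ it is therefore at most $(1-c)^m$. Hence the $k$-th singular value of $Q$ is at most $\theta/4$. It follows that $T(\ball(p_i,\rho_i))$ lies within $\theta\rho_i/2$ of a $(k-1)$-dimensional disc of radius $\rho_i$. Use the balls of radius $\theta\rho_i$ centered on a $(\theta\rho_i/2)$-net of this disc.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:euclid}]
Let $\theta_l=2^{-l}\eta/(4C_2)$ for $l\geq0$, so that $\prod(1+\theta_l)\leq1+\eta$. Apply Lemma \ref{l:thin} to the given cover with $\theta=\theta_0$ to get $T_0$ and a cover of $T_0(A)$. Apply it to the new cover with $\theta=\theta_1$ to get $T_1$, and so on.

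Step $l$ multiplies the sum of the $k$-th powers of the radii by at most $C_2\theta_l\leq2^{-l}$. After $l$ steps this sum is at most $2^{-l(l-1)/2}D^k$. The displacements of the maps $T_l$ therefore add up to
\[
\lesssim\sum_{l\geq0}\theta_l^{-3}\,2^{-l(l-1)/2k}D\lesssim\eta^{-3}D .
\]
So the compositions $T_l\circ\dots\circ T_0$ converge uniformly to a $(1+\eta)$-Lipschitz map $T$ with the required displacement.

Let $N_0$ be the number of balls in the original cover, and let $t_l=\theta_0\cdots\theta_{l-1}$. The limit of the compositions of $T_l,T_{l+1},\dots$ is $2$-Lipschitz. Hence $T(A)$ is covered by $N_0C_2^l\,t_l^{1-k}$ balls of radius $2t_lD$. Since $\log(1/t_l)=\frac12l^2\log2+O(l)$, we conclude that $\udim T(A)\leq k-1$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{l:convex}. Let $a=2(\sum\rho_i^k)^{1/k}$, so that $\ball(0,a)$ has at least $2^k$ times the measure of $U$. By Brenier's theorem \cite{Br}, there is a convex $a$-Lipschitz function $\psi:\R^k\to\R$ whose gradient transports the uniform probability measure on $U$ to that on $\ball(0,a)$. By McCann's Jacobian equation \cite[Theorem 4.4]{Mc}, its Alexandrov Hessian satisfies
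\[
\det D^2\psi\geq2^k\qquad\text{almost everywhere in }U .
\]
We regularize $\psi$ in the manner of Lasry and Lions \cite{LL}:
\[
\zeta(p)=\max_w\Big(\psi(p+w)-\tfrac12|w|^2\Big),\qquad\varphi(x)=\min_p\Big(\zeta(p)+\tfrac12|x-p|^2\Big).
\]
Both functions are convex and $a$-Lipschitz, and $\varphi\geq\psi$. The function $\varphi$ is the Moreau envelope of $\zeta$. Thus the minimum is attained at a unique point $p(x)$, characterized by $x-p(x)\in\partial\zeta(p(x))$, and $\nabla\varphi(x)=x-p(x)$ is $1$-Lipschitz.

Almost every $x\in U$ is a point where $\nabla\varphi$ is differentiable and $\psi$ has a second order expansion with $\det D^2\psi(x)\geq2^k$. Fix such a point. If $\varphi(x)=\psi(x)$, then $0\leq D^2\psi(x)\leq D^2\varphi(x)\leq I$, which is impossible. So $\varphi(x)>\psi(x)$.

Let $p=p(x)$, and choose $x'$ with $\zeta(p)=\psi(x')-\frac12|x'-p|^2$. Then
\[
\psi(x')=\zeta(p)+\tfrac12|x'-p|^2\geq\varphi(x')\geq\psi(x').
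\]
Hence $x'\neq x$ and $p(x')=p$. The set where $p(\cdot)=p$ is the convex set $p+\partial\zeta(p)$. So $\nabla\varphi(y)=y-p$ for all $y$ on the segment from $x$ to $x'$. Therefore $x'-x$ is an eigenvector of $D^2\varphi(x)$ with eigenvalue $1$. Since $D^2\varphi(x)\geq0$, we get $\Delta\varphi(x)\geq1$, which proves Lemma \ref{l:convex}.

\end{document}
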